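# Yau's lower bound for sums of Laplace eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed smooth Riemannian manifold, the zero set of any nonzero sum of $m$ nonconstant Laplace eigenfunctions has hypersurface measure at least $c\sqrt\lambda$, where $\lambda$ is the smallest eigenvalue present. The constant depends only on the manifold and on $m$. This is a Sturm–Hurwitz theorem in every dimension, and it extends Logunov's theorem, which is the case $m=1$. The order $\sqrt\lambda$ is sharp, and the dependence on $m$ cannot be removed.

## 1. Introduction

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$. An **$m$-sum** is a real function
$$f=\phi_1+\dots+\phi_k,\qquad -\Delta\phi_j=\mu_j^2\phi_j,\quad \phi_j\not\equiv0,\quad 0<\mu_1<\dots<\mu_k,\quad 1\le k\le m .$$
The $\phi_j$ are not normalized, and only distinct eigenvalues are counted. Write $Z_f=\{f=0\}$.

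On the circle, the Sturm–Hurwitz theorem says that $f$ has at least as many zeros as its lowest term (see [BH]). The corresponding problem in higher dimensions is whether $\mathcal H^{n-1}(Z_f)\gtrsim\mu_1$, uniformly in the coefficients and in the higher frequencies.

### Previous results

*One eigenfunction.* For $m=1$ this is the lower bound in Yau's conjecture. It was proved by Brüning [Br] and Yau for surfaces, by Donnelly and Fefferman [DF] for analytic metrics, and by Logunov [L2] in general. The local estimate behind Logunov's theorem has since been sharpened for Euclidean harmonic functions [LPS, W].

*Measure bounds for sums.* Steinerberger [S2] and Sagiv and Steinerberger [SS] proved lower bounds that depend on norms of $f$. The best bound of this type that I know combines the transport estimate of Carroll, Massaneda and Ortega-Cerdà [CMO] with the sharp uncertainty principle of Cavalletti and Farinelli [CF] (see also [DPF]):
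$$\mathcal H^{n-1}(Z_f)\ge c\,\mu_1\,\frac{\|f\|_{L^1}}{\|f\|_{L^\infty}} .$$
Even for $m=2$, the last factor can decay like a power of the top frequency, as zonal harmonics show.

*Density for sums.* Decio [De] proved that $Z_f$ meets every ball of radius $C(M,m)/\mu_1$. He also observed that a sum of two eigenfunctions can have isolated zeros and arbitrarily small nodal components. He wrote that this "appears to be an essential difficulty in obtaining lower measure bounds for the zero set, even in two dimensions".

### The new result

**Theorem 1.** *For every $m\ge1$ there are $c,C>0$, depending only on $(M,g)$ and $m$, such that every $m$-sum $f$ with lowest frequency $\mu_1$ satisfies*
$$\mathcal H^{n-1}(Z_f)\ge c\,\mu_1 .$$
*Moreover, $\mathcal H^{n-1}\big(Z_f\cap B(x,C/\mu_1)\big)\ge c\,\mu_1^{1-n}$ for every $x\in M$.*

To my knowledge this is new for every $m\ge2$, even for surfaces and for analytic metrics. In the analytic case, the upper bound of Jerison and Lebeau [JL] then gives the two-sided Sturm theorem $c\mu_1\le\mathcal H^{n-1}(Z_f)\le C\mu_k$.

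Section 6 shows that the order $\mu_1$ is sharp and that $c$ must depend on $m$. I do not determine the optimal dependence on $m$.

### Method

The main idea comes from Steinerberger [S1], who builds on Kozma and Oravecz [KO]: remove the top frequency by averaging against a positive kernel whose range is one wavelength, and then induct. In [S1] this produces one zero in each sufficiently large ball on tori, spheres, $\mathbb R^2$ and $\mathbb R^3$. The measure of the zero set is not considered there.

We fix the nodal measure $\nu$ of the original function and show inductively that it controls all the averaged functions. Where $\nu$ is small, averaging causes no substantial cancellation. Where $\nu$ is moderate, the averaged function cannot grow too fast. After the last averaging everything has cancelled, so $\nu$ is nowhere small.

Each inductive step adapts the tunnel and infimum arguments of [L2]. Balls of stable growth are used as in [LPS], and a related use of moments appears in [W]. Lemma 7 is a quantitative relative of Decio's integral Harnack inequality [De].

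Throughout, balls are closed geodesic balls and $|E|$ denotes volume. Constants $c,C>0$ depend only on $(M,g)$ and $m$ unless indicated otherwise.

## 2. Positive averages that remove a frequency

Put
$$\kappa(z)=\frac{\int_0^1(1-s^2)^n\cos(sz)\,ds}{\int_0^1(1-s^2)^n\,ds},\qquad K_t=\kappa\big(t\sqrt{-\Delta}\big).$$
The even entire function $\kappa$ is a multiple of $z^{-n-1/2}J_{n+1/2}(z)$. Let $z_0$ be its first positive zero. Then $K_{z_0/\mu}$ annihilates the frequency $\mu$ and multiplies each lower frequency by a positive number.

The next lemma is a direct consequence of the Hadamard parametrix, and I claim no novelty for it. See [Mu] for a related short-range coupling for one eigenfunction.

**Lemma 2.** *There is $t_0>0$ such that, for $0<t\le t_0$, the kernel $K_t(x,\cdot)$ is a probability density supported in $B(x,t)$, and $K_t(x,y)\ge ct^{-n}$ when $d(x,y)\le t/2$.*

*Proof.* Write $d=d(x,y)$, and let $\chi_+^b(u)=u_+^b/\Gamma(b+1)$, continued analytically in $b$. By the Hadamard parametrix ([Be]; [So, Chapters 2–3]), for small $s>0$,
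$$\cos(s\sqrt{-\Delta})(x,y)=\sum_{j=0}^{j_0}u_j(x,y)\,s\,\chi_+^{\,j-(n+1)/2}(s^2-d^2)+R(s,x,y).$$
Here the $u_j$ are smooth near the diagonal, $u_0(x,x)>0$, and $R$ is bounded if $j_0$ is large. By finite propagation speed, $R=0$ for $s<d$.

We have $K_t=c_nt^{-2n-1}\int_0^t\chi_+^n(t^2-s^2)\cos(s\sqrt{-\Delta})\,ds$, and
$$\int_0^t\chi_+^n(t^2-s^2)\,2s\,\chi_+^b(s^2-d^2)\,ds=\chi_+^{n+b+1}(t^2-d^2).$$
This is the beta integral for $\operatorname{Re}b>-1$. As an identity of distributions in $y$, it continues analytically to $\operatorname{Re}b>-(n+2)/2$.

The contribution of $R$ to the integral is at most $Ct(t^2-d^2)_+^n\le Ct^n(t^2-d^2)_+^{(n+1)/2}$ in absolute value. Hence
$$K_t(x,y)=t^{-2n-1}(t^2-d^2)_+^{(n+1)/2}\big(c_n'u_0(x,y)+O(t^2)\big),\qquad c_n'>0 .$$
This gives the support, positivity and lower bound. Finally, $K_t1=\kappa(0)=1$. ∎

## 3. Three quoted results

Let $h\not\equiv0$ be harmonic on $M\times\mathbb R$. Let $\tilde B(X,s)$ denote a ball in $M\times\mathbb R$, and set
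$$\tilde S(X,s)=\sup_{\tilde B(X,s)}|h|,\qquad \tilde N(X,s)=\log\frac{\tilde S(X,\ell s)}{\tilde S(X,s)},\qquad \ell=10(n+1).$$
The following hold for all sufficiently small radii. The constants and the allowed radii do not depend on $h$.

**(F1) Almost monotonicity** ([GL]; in this form [L2, §4]). If $2s\le s'$, then
$$\log\frac{\tilde S(X,2s)}{\tilde S(X,s)}\le C+C\log\frac{\tilde S(X,2s')}{\tilde S(X,s')}.$$

**(F2) Counting cubes** ([L1, Theorem 5.1]; in this form [L2, Theorem 5.1]). Each point has a normal coordinate neighbourhood with the following property. For a cube $Q$ in it, put
$$\tilde N(Q)=\sup\{\tilde N(X,s):X\in Q,\ s\le\operatorname{diam}Q\}.$$
If $Q$ is divided into $J^{n+1}$ equal subcubes, then fewer than $\frac12J^n$ of these subcubes $P$ satisfy
$$\tilde N(P)>\max\{\tilde N(Q)/(1+c),\,N_0\}.$$
The integer $J\ge2$ and $c>0$ depend only on $n$, and $N_0$ depends only on the neighbourhood.

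**(F3) Propagation of smallness** ([LM, Theorem 2.1 and Proposition 4.1]). If $E\subset\tilde B(X,s)$ and $|E|\ge\varepsilon s^{n+1}$, then
$$\tilde S(X,s)\le C\big(\sup\nolimits_E|h|\big)^\gamma\,\tilde S(X,2s)^{1-\gamma}.$$
Here $C$ and $\gamma\in(0,1)$ depend only on $(M,g)$ and $\varepsilon$.

Fix $A=2000(n+1)^2$. Cover $M$ by finitely many normal charts that are so small that Euclidean and Riemannian distances differ by a factor of at most $1.01$, and (F2) applies in the product of each chart with an interval around $0$. Fix $r_*\le t_0/6$ so small that every ball $B(x,2Ar_*)$ lies in a chart and (F1)–(F3) apply at radii up to $2Ar_*$.

## 4. Sums of eigenfunctions below their shortest wavelength

In this section $G=\sum\psi_j$ is an $m$-sum with frequencies $\mu_j$. Its harmonic extension to $M\times\mathbb R$ is
$$h(x,t)=\sum\psi_j(x)\cosh(\mu_jt).$$
Call $r$ **admissible** if $0<r\le r_*$ and $r\max_j\mu_j\le z_0$. Define
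$$S(x,r)=\sup_{B(x,r)}|G|,\qquad N(x,r)=\log\frac{S(x,2r)}{S(x,r)},\qquad \Lambda(x,r)=1+\log\frac{S(x,Ar)}{S(x,r)}.$$
We have $S>0$. Indeed, if $G$ vanished on an open set, so would every $\Delta^iG$ and hence every $\psi_j$, contradicting unique continuation. We will often use the chain inequality
$$\log S(y,s)\le\log S(x,s)+N(x,s)\qquad\text{if } d(x,y)\le s. \tag{1}$$

**Lemma 3.** *Let $r$ be admissible, $0<s\le Ar$ and $|t|\le Ar$. Then:*

(a) $\displaystyle\sup_{B(x,s)}\Big(s|\nabla G|+\sum_{0\le i<m}s^{2i}|\Delta^iG|\Big)\le Cs^{-n}\int_{B(x,3s/2)}|G|$;

(b) $\sup_{B(x,s)}|h(\cdot,t)|\le C(r/s)^{2m}S(x,2s)$;

(c) $|G(x)|\le C(r/s)^{2m}\sup_{|t'-t|\le s}|h(x,t')|$;

(d) $|K_{6r}G(x)|\le CS(x,r)$.

*Proof.* We have $\prod_j(s^2\Delta+s^2\mu_j^2)G=0$ and $s\mu_j\le Az_0$. After rescaling by $s$, this is a uniformly elliptic equation of order at most $2m$ with uniformly smooth coefficients. Interior estimates give (a).

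For a smooth function $\Phi$, we have $\Phi(-r^2\Delta)G=\Pi(-r^2\Delta)G$, where the polynomial $\Pi$ has degree less than $m$ and interpolates $\Phi$ at the points $r^2\mu_j^2\in[0,z_0^2]$. By Newton's formula, the coefficients of $\Pi$ are bounded by $C\|\Phi\|_{C^m[0,z_0^2]}$, however close these points are. Taking $\Phi(u)=\cosh((t/r)\sqrt u)$ and $\Phi(u)=\kappa(6\sqrt u)$, and using (a), gives (b) and (d).

The function $w=h(x,\cdot)$ solves $\prod_j(\partial_t^2-\mu_j^2)w=0$. The one-dimensional interior estimate gives $s^i|w^{(i)}(t)|\le C\sup_{[t-s,t+s]}|w|$ for $i<2m$. Gronwall's inequality gives $|w(0)|\le C\sum_{i<2m}r^i|w^{(i)}(t)|$. Together these prove (c). ∎

**Lemma 4.** *There are $p\ge2$ and $b\in(0,1)$, depending only on $n$, such that for admissible $r$ and $0<s\le r$:*

(a) $N(x,s)\le C\Lambda(x,r)$;

(b) $\displaystyle r^{-n}\int_{B(x,5r)}N(y,s)^p\,dy\le C\Lambda(x,r)^p(s/r)^{1+b}+C\log^p(2r/s)$.

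*Proof.* Let $Q$ be the coordinate cube in $M\times\mathbb R$ of side $12r$ centred at $(x,0)$, and put $s'=2\ell\operatorname{diam}Q$. Then $6s'\le Ar$. For $X\in Q$,
$$B(x,r)\times\{0\}\subset\tilde B(X,s'),\qquad \tilde B(X,2s')\subset B(x,3s')\times[-3s',3s'].$$
Lemma 3(b) and (F1) therefore give
$$\tilde N(Q)\le C\Lambda(x,r). \tag{2}$$

For $X=(y,t)\in Q$, parts (c) and (b) of Lemma 3 give
$$S(y,2s)\le C(r/s)^{2m}\tilde S(X,3s),\qquad \tilde S(X,s/2)\le C(r/s)^{2m}S(y,s).$$
Since $\ell\ge6$, it follows that
$$N(y,s)\le\tilde N(X,s/2)+C\log(2r/s). \tag{3}$$
When $t=0$, we may apply Lemma 3 with the admissible radius $s$ in place of $r$. The last term of (3) is then a constant, and (2) gives (a).

For (b), put $W(P)=\tilde N(P)^p$ if $\tilde N(P)>N_0$, and $W(P)=0$ otherwise. The quantity $\tilde N(P)$ is monotone under inclusion. So by (F2), the sum of $W$ over the $J^{n+1}$ children of a cube $P$ is at most
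$$\Big(\tfrac12J^n+J^{n+1}(1+c)^{-p}\Big)W(P)\le\tfrac23J^nW(P),$$
once $p$ is large. Hence the average of $W$ over the $i$-th generation of subcubes of $Q$ is at most $(2/(3J))^i\,\tilde N(Q)^p$.

Take the last generation whose side length is at least $s$. On each cube $P$ of that generation, $\tilde N(X,s/2)^p\le N_0^p+W(P)$. Average the $p$-th power of (3) over $Q$ and use (2). This gives (b), with $b=\log(3/2)/\log J$. ∎

Since $\min_xS(x,r)>0$, part (a) shows that for each fixed $G$,
$$\sup_{x\in M,\ s>0}N(x,s)<\infty. \tag{4}$$
This bound depends on $G$, and we use it only qualitatively.

The next lemma shows that a ball of large, stable growth contains many small balls of large growth. They fill more volume than a neighbourhood of a hyperplane would.

**Lemma 5.** *Let $\beta=b/(p-1)$. For every $\Gamma\ge1$ there are $c_\Gamma,N_\Gamma>0$ with the following property. Suppose that $r$ is admissible and*
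$$N:=N(x,r)\ge N_\Gamma,\qquad\Lambda(x,r)\le\Gamma N,\qquad 2\le r/s\le\sqrt N .$$
*Then $U=\{y\in B(x,5r):N(y,s)\ge N^{1/3}\}$ satisfies $|U|\ge c_\Gamma r^n(s/r)^{1-\beta}$.*

*Proof.* Normalize $S(x,r)=1$ and put $v(y)=\log S(y,s)$. Then $v\le0$ on $B(x,r/2)$. We first find a set of volume at least $c_\Gamma r^n$ on which $v>N/2$.

Let $\delta$ be the reciprocal of a large integer, to be chosen. The function $\log S(x,\cdot)$ increases by at most $\Gamma N$ on $[2r,3r]$. So some $u\in[2r,3r-\delta r]$ satisfies
$$S(x,u+\delta r)\le e^{\delta\Gamma N}S(x,u).$$
Choose $z\in B(x,u)$ with $|G(z)|=S(x,u)\ge e^N$. Put $\tau=\delta r/8$ and
$$E=\{y\in B(z,\tau):v(y)\le N/2\}.$$

Suppose that $|E|\ge\frac12|B(z,\tau)|$. By Lemma 3(b),
$$\sup_{E\times[-\tau,\tau]}|h|\le C(r/s)^{2m}e^{N/2}\le CN^me^{-N/2}|G(z)|.$$
The same lemma, with the admissible radius $4\tau$, gives
$$\tilde S((z,0),4\tau)\le CS(z,8\tau)\le Ce^{\delta\Gamma N}|G(z)|.$$
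Apply (F3) to the set $E\times[-\tau,\tau]\subset\tilde B((z,0),2\tau)$. Its constants do not depend on $\delta$, and we obtain
$$1\le C\big(N^me^{-N/2}\big)^\gamma e^{\delta\Gamma N}.$$
Fix $\delta\le\gamma/(4\Gamma)$. This inequality is then false for large $N$. Hence $E'=B(z,\tau)\setminus E$ has volume at least $c_\Gamma r^n$.

Now work in a chart. Let $I=\lceil4r/s\rceil$, and for $y\in E'$ put $y_i=y-\frac iI(z-x)$, $0\le i\le I$. These points lie in $B(x,5r)$, consecutive points are within distance $s$, and $y_I\in B(x,r/2)$. By (1),
$$N/2\le v(y_0)-v(y_I)\le\sum_{i=1}^IN(y_i,s).$$
Each map $y\mapsto y_i$ is a translation. Integrating over $E'$ therefore gives
$$r^{-n}\int_{B(x,5r)}N(y,s)\,dy\ge c_\Gamma Ns/r .$$

Since $Ns/r\ge\sqrt N$, the complement of $U$ contributes at most half of this lower bound when $N$ is large. Also $N^p(s/r)^{1+b}\ge N$, so the logarithmic term in Lemma 4(b) can be absorbed into the first term. Hölder's inequality gives
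$$c_\Gamma N\,\frac sr\le\Big(\frac{|U|}{r^n}\Big)^{1-1/p}\,C_\Gamma N\Big(\frac sr\Big)^{(1+b)/p}.$$
Rearranging proves the lemma. ∎

**Lemma 6.** *Let $a\ge1$ and $\Gamma=1+2^{a+1}A$. If $r$ is admissible and $N(x,r)\ge1$, there are $y\in B(x,2Ar)$ and $0<s\le r$ such that*
$$N(y,s)\ge(r/s)^aN(x,r),\qquad\Lambda(y,s)\le\Gamma N(y,s).$$

*Proof.* If $\Lambda(x,r)\le\Gamma N(x,r)$, stop. Otherwise, join $x$ to a maximum point of $|G|$ on $B(x,Ar)$ by points $x_0=x,\dots,x_{2A}$ of that ball, with steps of length at most $r/2$. By (1),
$$(\Gamma-1)N(x,r)\le\log\frac{S(x,Ar)}{S(x,r)}\le\sum_{i<2A}N(x_i,r/2).$$
So $N(x_i,r/2)\ge2^aN(x,r)$ for some $i$. Replace $(x,r)$ by $(x_i,r/2)$ and repeat. The process stops by (4), and the centre moves by at most $2Ar$ in total. ∎

For $0<\varepsilon\le1$, call $G$ **$\varepsilon$-balanced at $(x,r)$** if there are $y_+,y_-\in B(x,6r)$ such that $\pm G>0$ on $B(y_\pm,\varepsilon r)$.

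**Lemma 7.** *There are constants $c_0\in(0,1)$ and $N_*\ge1$ with the following property. Suppose that $r$ is admissible and*
$$N(x,r)\ge N_*\qquad\text{or}\qquad|K_{6r}G(x)|<c_0S(x,r).$$
*Then $G$ is $\varepsilon$-balanced at $(x,r)$, with $\varepsilon=c\,S(x,r)/S(x,8r)$.*

*Proof.* Write $K=K_{6r}$. By Lemmas 2 and 3(a), we can choose $c_0$ so that
$$K|G|(x)\ge cr^{-n}\int_{B(x,3r)}|G|\ge2c_0S(x,2r).$$
Either hypothesis gives $|KG(x)|\le c_0S(x,2r)$. For the first hypothesis, this follows from Lemma 3(d) if $N_*$ is large. The positive and negative parts of $G$ therefore satisfy
$$KG_\pm(x)=\tfrac12\big(K|G|(x)\pm KG(x)\big)\ge\tfrac12c_0S(x,r).$$
Since $K(x,\cdot)$ is a probability density on $B(x,6r)$, that ball contains points $y_\pm$ with $\pm G(y_\pm)\ge\frac12c_0S(x,r)$. By Lemma 3(a), $|\nabla G|\le CS(x,8r)/r$ on $B(y_\pm,r)$. The conclusion follows. ∎

## 5. Removing the frequencies one at a time

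It suffices to treat a sum $f$ with exactly $m$ frequencies. Let $\nu$ be the restriction of $\mathcal H^{n-1}$ to $Z_f$. If $B(w,R)\subset V$ for all $w\in U$, then Fubini's theorem gives
$$\int_U\nu(B(w,R))\,dw\le CR^n\nu(V). \tag{5}$$
(If $\nu(V)=\infty$, there is nothing to prove.) Set
$$r_k=\frac{z_0}{6\mu_k},\qquad r_{m+1}=0,\qquad f_m=f,\qquad f_{k-1}=K_{6r_k}f_k .$$
Then $f_k$ has exactly the frequencies $\mu_1,\dots,\mu_k$, and $f_0=0$. Write $S_k,N_k$ for the quantities of Section 4 associated with $f_k$.

Call $k$ **fine** if $4r_k\le r_*$. In that case all larger indices are fine, and every $r\le4r_k$ is admissible for $f_k$. A positive number divided by $r_{m+1}$ is read as $\infty$.

**Proposition 8.** *For $1\le k\le m$ there are $L_k,p_k\ge1$ and $\eta_k\in(0,1]$, depending only on $(M,g)$, $m$ and $k$, with the following property. Suppose that $k$ is fine, and put*
$$\Theta_k(x)=r_k^{1-n}\,\nu(B(x,L_kr_k)).$$
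*Then for every $x\in M$:*

**(I)** *If $\Theta_k(x)\le\eta_k$, then $|f_{k-1}(x)|\ge c_0S_k(x,r_k)$.*

**(II)** *If $2+\Theta_k(x)\le\eta_k\,r_k/r_{k+1}$, then $N_k(x,r_k)\le(2+\Theta_k(x))^{p_k}$.*

*Proof.* We use downward induction on $k$. The base case $k=m$ is proved along with the inductive step.

Both statements remain true when $L_k,p_k$ increase and $\eta_k$ decreases. So we may assume that they hold for all $j>k$ with common constants $L',p',\eta'$. If $k=m$, put $L'=1$. Set
$$G=f_k,\qquad\rho=r_{k+1},\qquad L=3A+6m+L',\qquad D(x,r)=r^{1-n}\nu(B(x,Lr)).$$
The symbols $S,N,\Lambda$ without subscripts refer to $G$. If $k<m$, statement (I) at level $k+1$ gives
$$G(y)=0\quad\Longrightarrow\quad\nu(B(y,L'\rho))>\eta'\rho^{n-1}. \tag{6}$$

**Step 1: a balanced ball for $G$ carries nodal measure of $f$.** *If $\rho\le r\le r_*$ and $G$ is $\varepsilon$-balanced at $(x,r)$, then*
$$\nu\big(B(x,(7+L')r)\big)\ge c(\varepsilon r)^{n-1}. \tag{7}$$

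In a chart, consider the segments $[y_-+w,\ y_++w]$ with $w\perp(y_+-y_-)$ and $|w|\le\varepsilon r/2$. Each lies in $B(x,7r)$ and contains a zero of $G$.

If $k=m$, then $G=f$, and orthogonal projection gives (7).

If $k<m$, take a maximal $3L'\rho$-separated set of such vectors $w$. It has at least $c(\varepsilon r/(L'\rho))^{n-1}$ elements. Choose one zero on each corresponding segment. The balls of radius $L'\rho$ about these zeros are disjoint, so (6) gives (7).

This step does not use the assumption that $k$ itself is fine.

**Step 2: a crude growth bound.** *Let $k<m$. There are $c_1>0$ and $q\ge1$ with the following property. If $\rho\le r\le4r_k$ and*
$$2+D(x,r)\le c_1r/\rho, \tag{8}$$
*then*
$$N(y,s)\le(r/\rho)^q\qquad\text{for all }y\in B(x,2Ar),\ 0<s\le r. \tag{9}$$

Take $c_1\le\min\{1/2,\eta'\}$. Put $T=r/\rho$ and $T_j=r/r_j$. By (8),
$$T\ge2/c_1,\qquad\nu(B(x,Lr))\le c_1Tr^{n-1}.$$

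Fix $y\in B(x,2Ar)$. For each $j>k$, (5) and Chebyshev's inequality give
$$\big|\{w\in B(y,r):\Theta_j(w)>\eta'\}\big|\le Cr_j\,\nu(B(x,Lr))\le Cc_1r^n,$$
where $C$ does not depend on $c_1$. If $c_1$ is small, some $w_0\in B(y,r)$ therefore satisfies $\Theta_j(w_0)\le\eta'$ for every $j>k$. Applying (I) repeatedly at $w_0$ gives
$$S(y,r)\ge|f_k(w_0)|\ge c_0^m\,S_j(w_0,r_j)\qquad(k<j\le m). \tag{10}$$

Next we look for a large gap between consecutive scales. Let $j>k$ be the least index with $T_{j+1}\ge T_j^{n+2}$. It exists because $T_{m+1}=\infty$, and it satisfies
$$T\le T_j\le T^{(n+2)^m}.$$
For every $w\in B(y,(A+6m)r)$,
$$2+\Theta_j(w)\le2+c_1T\,T_j^{n-1}\le T_j^n\le\eta'T_j^{n+1}\le\eta'\,r_j/r_{j+1}.$$
So (II) at level $j$ gives $N_j(w,r_j)\le T_j^{np'}$ throughout that ball. Any point of the ball can be joined to $w_0$, within the ball, by at most $CT_j$ steps of length at most $r_j$. By (1),
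$$S_j\big(y,(A+6m)r\big)\le\exp\big(CT_j^{np'+1}\big)\,S_j(w_0,r_j). \tag{11}$$

Finally, $f_k$ is obtained from $f_j$ by probability averages whose total range is at most $6m\rho$. Hence
$$S(y,Ar)\le S_j\big(y,(A+6m)r\big).$$
Together with (10) and (11), this gives $\Lambda(y,r)\le CT_j^{np'+1}$. Since $T\ge2$, Lemma 4(a) now gives (9) for a suitable $q$.

If $k=m$, put $c_1=q=1$. Then (8) and (9) hold trivially, because $\rho=0$.

**Step 3: large growth of $G$ forces nodal measure of $f$.** Define
$$\mathcal F=\{(x,r):r>0,\ \rho\le r\le4r_k,\ N(x,r)\ge N_*\},\qquad\theta=\min\{1,\inf\nolimits_{\mathcal F}D\}.$$
By (4), Lemma 7 and Step 1, we have $\theta>0$. We must show that $\theta$ is bounded below independently of $f$.

*Claim. There are constants $N^\sharp,\alpha,c_2>0$ such that every $(x,r)\in\mathcal F$ satisfying (8) has one of the following properties:*
$$N(x,r)\le N^\sharp\ \text{ and }\ D(x,r)\ge c_2, \tag{12}$$
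$$D(x,r)\ge2\theta\,N(x,r)^\alpha. \tag{13}$$

To prove the claim, put
$$\sigma=\frac1{2q},\qquad\alpha=\frac{\sigma\beta}4,\qquad a=\max\Big\{2q,\ \frac{2(n-1)}{\sigma\beta}\Big\}.$$
Apply Lemma 6 with this $a$ to obtain $(y,s)$, and write $N'=N(y,s)$. Then
$$N'\ge N(x,r),\qquad r/s\le(N')^{1/a},\qquad\Lambda(y,s)\le\Gamma N'.$$

*Suppose first that $N'>N^\sharp$,* where $N^\sharp$ is a large constant. Put $s'=s\,(N')^{-\sigma}$. By (9),
$$r/s'\le(N')^{1/a+\sigma}\le(N')^{1/q}\le r/\rho .$$
Thus $s'\ge\rho$. This is the only place where Step 2 is used.

If $N^\sharp$ is large, then $Ls'\le r$, $(N')^{1/3}\ge N_*$, and Lemma 5 applies at $(y,s)$ with small radius $s'$. It gives a set $U\subset B(y,5s)$ such that
$$|U|\ge cs^n(s'/s)^{1-\beta},\qquad(w,s')\in\mathcal F\ \text{ for all }w\in U.$$
For $w\in U$, the ball $B(w,Ls')$ lies in $B(x,Lr)$ and has $\nu$-measure at least $\theta(s')^{n-1}$. By (5),
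$$\nu(B(x,Lr))\ge\frac{c\,\theta\,|U|}{s'}\ge c\,\theta\,s^{n-1}(N')^{\sigma\beta}\ge c\,\theta\,r^{n-1}(N')^{2\alpha}.$$
Here $c$ does not depend on $N^\sharp$. Fix $N^\sharp$ so large that also $c\,(N^\sharp)^\alpha\ge2$. Then (13) holds.

*Suppose instead that $N'\le N^\sharp$.* Then $s\ge cr$ and $S(y,8s)\le e^{\Gamma N^\sharp}S(y,s)$. Since $N'\ge N_*$, Lemma 7 shows that $G$ is $c$-balanced at $(y,s)$. It is therefore $c$-balanced at $(y,r)$, with a smaller $c$. As $B(y,(7+L')r)\subset B(x,Lr)$, Step 1 gives (12). This proves the claim.

It remains to consider $(x,r)\in\mathcal F$ for which (8) fails. Then $k<m$, and either $D(x,r)\ge1$ or $r\le3\rho/c_1$. In the second case, Lemma 7 provides a zero of $G$ in $B(x,6r)$, and (6) gives $D(x,r)\ge c$.

Thus $D\ge\min\{c_3,2\theta\}$ on all of $\mathcal F$, for a constant $c_3\in(0,1]$. It follows that $\theta\ge\min\{c_3,2\theta\}$. Since $\theta>0$, we conclude that
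$$\theta\ge c_3. \tag{14}$$

**Step 4: closing the induction.** Take $L_k=4L$, and let $\eta_k<\min\{c_1,c_3\}$ be small. Then
$$D(x,r)\le\Theta_k(x)\qquad\text{for }r=r_k,\ 2r_k,\ 4r_k.$$

The hypothesis of (II) implies (8) with $r=r_k$. By the claim and (14),
$$N(x,r_k)\le\max\big\{N_*,\ N^\sharp,\ (\Theta_k(x)/c_3)^{1/\alpha}\big\}.$$
This is at most $(2+\Theta_k(x))^{p_k}$ if $p_k$ is large, which proves (II).

Now assume the hypothesis of (I). By (14), none of $(x,r_k)$, $(x,2r_k)$, $(x,4r_k)$ belongs to $\mathcal F$. Hence
$$S(x,8r_k)\le e^{3N_*}S(x,r_k).$$
Suppose that $|f_{k-1}(x)|=|K_{6r_k}G(x)|<c_0S(x,r_k)$. By Lemma 7, $G$ is $c$-balanced at $(x,r_k)$, so Step 1 gives $\Theta_k(x)\ge c$. This is a contradiction once $\eta_k$ is small enough, which proves (I). ∎

## 6. Proof of Theorem 1, and sharpness

*Case 1: the index $1$ is fine.* Since $f_0=0$ and $S_1>0$, statement (I) forces
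$$\nu(B(x,L_1r_1))>\eta_1r_1^{n-1}\qquad\text{for every }x\in M.$$
As $r_1=z_0/(6\mu_1)$, this is the local assertion. Integrating in $x$ and using (5) gives $\nu(M)\ge c/r_1\ge c\mu_1$.

*Case 2: the index $1$ is not fine.* Then $\mu_1$ lies between two positive constants. For large $C$ we have $B(x,C/\mu_1)=M$, so both assertions reduce to $\nu(M)\ge c$.

Let $k$ be the largest index that is not fine. Then $f_k$ is a nonzero element of the fixed finite-dimensional space $\mathcal V$ spanned by the eigenfunctions with frequency in $(0,\,2z_0/(3r_*))$.

Every nonzero $G\in\mathcal V$ has mean zero and a zero set with empty interior. The closures of $\{G>0\}$ and $\{G<0\}$ are therefore nonempty and cover $M$. Since $M$ is connected, they share a point $x$. So $G$ is $\varepsilon$-balanced at $(x,r_*)$ for some $\varepsilon>0$. This property is open in $G$. By compactness of the unit sphere of $\mathcal V$, one value of $\varepsilon$ works for all nonzero $G\in\mathcal V$, with $x$ depending on $G$.

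Either $k=m$ or $k+1$ is fine. So Step 1 applies to $f_k$ with $r=r_*$, and it gives $\nu(M)\ge c$. ∎

**The order $\mu_1$ is sharp for every $m$.** On the torus $\mathbb R^n/2\pi\mathbb Z^n$, take integers $0<j_1<\dots<j_m$ and put
$$f=\sin(j_1x_1)+\varepsilon\sum_{k\ge2}\sin(j_kx_1).$$
For small $\varepsilon$, the set $Z_f$ consists of exactly $2j_1$ parallel subtori, however large the other frequencies are.

**The constant must depend on $m$, even as $\mu_1\to\infty$.** On the same torus, fix a small $\delta>0$. Choose a smooth function of mean zero whose zero set is a sphere of radius $\delta$, with nonzero gradient on that sphere. A sufficiently good $C^1$ approximation by a real trigonometric polynomial $P$ of mean zero satisfies $\mathcal H^{n-1}(Z_P)\le C_n\delta^{n-1}$.

For each integer $j\ge1$, the function $f(x)=P(jx)$ has the same number of frequencies as $P$, and its lowest frequency is $\mu_1\ge j$. Also
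$$\mathcal H^{n-1}(Z_f)=j\,\mathcal H^{n-1}(Z_P)\le C_n\delta^{n-1}\mu_1 .$$
Since $\delta$ is arbitrary and $n\ge2$, no constant independent of $m$ is possible.
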